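\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,slashed}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\ep}{\epsilon}
\newcommand{\tom}{\tilde{\omega}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Integrality for Ginzburg-Landau Solutions]{Integrality for Ginzburg-Landau Solutions of Bounded Morse Index}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
On a closed Riemannian manifold of dimension $3\le n\le 5$, we prove that solutions of the Ginzburg-Landau equation with energy $O(|\log\ep|)$ and bounded Morse index concentrate on a stationary \emph{integral} $(n-2)$-varifold. This applies to the min-max solutions, and answers questions of Stern and of Pigati and Stern in these dimensions. The proof compares the second variation with the square of a Dirac operator, whose spectral flow counts the degree of a bundle of vortex sheets.
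\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(M,g)$ be a closed Riemannian manifold of dimension $n\ge3$. The critical points $u:M\to\R^2$ of the Ginzburg-Landau functionals
$$E_\ep(u)=\int_M e_\ep(u)=\int_M\frac12|du|^2+\frac{(1-|u|^2)^2}{4\ep^2}$$
are the solutions of
\begin{equation}\label{gl}
\Delta u+\ep^{-2}(1-|u|^2)u=0,
\end{equation}
and the Morse index of a solution is the index of the second variation
$$Q(w)=\int_M|dw|^2-\ep^{-2}(1-|u|^2)|w|^2+2\ep^{-2}(u\cdot w)^2 .$$

As $\ep\to0$, solutions with energy of order $|\log\ep|$ concentrate in codimension two. For minimizers, this was established by Bethuel-Brezis-H\'elein \cite{BBH} in the plane and by Lin-Rivi\`ere \cite{LR} in higher dimensions, where the limit is an area-minimizing integral current. For general solutions, the work of Bethuel-Brezis-Orlandi \cite{BBO}, carried over to manifolds in \cite{St1,St2,Ch}, gives along a subsequence
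\begin{equation}\label{limit}
\frac{e_\ep(u_\ep)}{\pi|\log\ep|}\,dv_g\ \rightharpoonup\ \|V\|+|\psi_0|^2dv_g ,
\end{equation}
where $V$ is a stationary rectifiable $(n-2)$-varifold and $\psi_0$ is a harmonic one-form.

In \cite{St1,St2}, Stern used a two-parameter min-max construction to produce solutions of Morse index at most two for which $V\ne0$, and asked whether the density of $V$ is an integer. Integrality holds for all critical points of the Allen-Cahn \cite{HT} and self-dual abelian Higgs \cite{PS1} energies. For (\ref{gl}), however, Pigati and Stern \cite{PS2} found that the densities of local limits fill out the set $\{1\}\cup[2,\infty)$. Their examples are rescalings of the helical solutions of \cite{DDMR}, in which several vortex sheets lie at a distance $\ep^\tau$ from one another. They asked whether stability or an index bound restores integrality. We show that it does, up to dimension five.

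\begin{thm}\label{main}
Let $3\le n\le5$, and let $u_\ep$ be solutions of $(\ref{gl})$ on $M^n$, for a sequence $\ep\to0$, with
$$E_\ep(u_\ep)\le C|\log\ep|\qquad\text{and}\qquad \mathrm{index}(u_\ep)\le C .$$
Then the varifold $V$ in $(\ref{limit})$ is integral.
\end{thm}

No assumption is made on the multiplicity of $V$, on the shape of the vortex sheets, or on the values of $\ep$. Combining Theorem \ref{main} with \cite{St2}, we obtain the following.

\begin{thm}\label{minmax}
On a closed manifold of dimension $3\le n\le 5$, every concentration varifold of the min-max solutions of \cite{St2} is integral. In particular, the Ginzburg-Landau min-max produces a nontrivial stationary integral $(n-2)$-varifold.
\end{thm}

\begin{remark}
The case $n\ge6$ is not settled here. The hypothesis $n\le5$ enters through the Hardy inequality (\ref{hardy}) in the proof of Proposition \ref{poinc}; the other arguments do not depend on the dimension in any essential way.
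\end{remark}

The proof has three parts. We first show that a smallest non-integer density produces a long, thin, stable tube of vortices, of total degree $|d|\ge2$. Nothing is known about the inside of this tube, where sheets of both orientations may branch and fold. Next, we prove a Poincar\'e inequality, which says that the sheets in a stable tube are all connected to one another: otherwise, dilating some of them relative to the rest would decrease the energy. Finally, we introduce a family of Dirac operators $\mathbb D_k$, $k\in\R$, for which $\|\mathbb D_k\Psi\|^2$ is the second variation plus a nonnegative term that vanishes on translations. Stability and the Poincar\'e inequality force the low modes of $\mathbb D_k$ to be translations of the whole tube, and these can account for a spectral flow of at most $2$. For topological reasons, the spectral flow is $\pm2d$.

Stability has recently been used in two related problems. Liu and Zhao \cite{LZ} classified the stable solutions of (\ref{gl}) in $\R^2$ with $|u|\to1$ at infinity, by a different method; we do not use their theorem. For the abelian Higgs model, Badran \cite{Ba} classified stable solutions in $\R^4$ with quadratic energy growth, and Badran-Guaraco-Halavati \cite{BGH} showed that stable solutions on three-manifolds converge to geodesics. As in those two papers, and in Micallef's theorem \cite{Mi}, we look for variations on which $Q$ almost vanishes and then apply the Cauchy-Schwarz inequality for $Q$. Proposition \ref{earn} is a form of Earnshaw's observation that the Hessian of a Coulomb energy is traceless; compare Serfaty's instability results in the plane \cite{Se}. The operator $\mathbb D_0$ is the fermionic operator of a Wess-Zumino model \cite{WZ}, and the use of index theory to force low modes follows Gromov-Lawson \cite{GL} and Vafa-Witten \cite{VW}.

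\section{Basic Estimates}

From now on, $u=u_\ep$ is a sequence of nonconstant solutions as in Theorem \ref{main}. We pass to subsequences without comment, and $o(1)$ refers to the limit $\ep\to0$. Put $m=n-2$ and $L=|\log\ep|$, let $J$ be the rotation of $\R^2$ by $\pi/2$, and set
$$\nu=\frac{1-|u|^2}{\ep^2},\qquad W=\frac{\ep^2\nu^2}{4},\qquad e=e_\ep(u),\qquad j=Ju\cdot du,\qquad\omega=dj .$$
The one-form $j$ and the stress tensor $T=e\,g-du\cdot du$ are divergence-free. The maximum principle gives
\begin{equation}\label{modica}
|u|\le1,\qquad|du|^2\le(1+C\ep^2)\nu
\end{equation}
(see \cite[Section 5]{St1}). Since
\begin{equation}\label{nueq}
\ep^2\Delta\nu=2|u|^2\nu-2|du|^2,
\end{equation}
we have $\nu>0$, and the Harnack inequality gives $|d\nu|\le C\nu/\ep$. The form $\Xi:=du-j\,Ju=u(u\cdot du)+(1-|u|^2)du$ therefore satisfies
\begin{equation}\label{core}
|\Xi|^2+\big(|du|^2-|j|^2\big)\le CW,\qquad|\omega|^2\le CW\nu .
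\end{equation}

Fix $\beta<1$ close to $1$, and call $\V=\{|u|\le\beta\}$ the vortex set. We write $N_t(X)$ for the $t$-neighborhood of a set $X$. A radius $r\le r_0(M)$ is \emph{admissible} if $r\ge\ep^{1-\alpha}$ for a fixed $\alpha>0$, on which constants may depend. We use the following results of \cite{BBO,BOS}, which are stated for general metrics in \cite{PS2}.

\begin{itemize}
\item[(F1)] For $r\le r_0$ we have $\int_{B_r}e\le CLr^m$, and
$$\frac{d}{dr}\Big(r^{-m}\int_{B_r}e\Big)=r^{-m}\int_{\partial B_r}|\partial_ru|^2+2r^{-m-1}\int_{B_r}W+O(Lr).$$
\item[(F2)] For admissible $r$, $\int_{B_r(x)}W\le Cr^m$. If $x\in\V$, then $\int_{B_r(x)}e\ge cLr^m$.
\item[(F3)] If $r$ is admissible and $B_r(x)\cap\V=\emptyset$, then $e(x)\le Cr^{-n}\int_{B_r(x)}e$.
\item[(F4)] For solutions with locally bounded normalized energy, in smoothly converging metrics, the normalized energy measures subconverge to the sum of a smooth measure and the weight of a stationary rectifiable $m$-varifold. This varifold has density at least $1$, and $\V$ converges to its support \cite[Section 1]{PS2}.
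\end{itemize}

Let $G$ be the Green's operator of the Hodge Laplacian. The kernels of $G$, $d^*G$ and $\Pi:=d^*dG$ are bounded by constant multiples of $\dist^{2-n}$, $\dist^{1-n}$ and $\dist^{-n}$. Testing (\ref{nueq}) gives $\int_{B_r}\nu\le CLr^m$. Together with (F1), this yields
$$\int W\dist(x,\cdot)^{-m}\le CL,\qquad\int\nu\dist(x,\cdot)^{-m}\le CL^2 .$$
By Schur's test, for any form $b$ and any function $\phi$,
\begin{equation}\label{trace}
|b|\le W|\phi|\ \Longrightarrow\ \langle b,Gb\rangle\le CL\int W\phi^2,\qquad\qquad\int\nu\phi^2\le CL^2\|\phi\|_{H^1}^2 .
\end{equation}
The bounds above are scale-invariant, so they also hold in the dilated metrics used below.

Let $\tilde j$ be the product of $j$ with a smooth function of $|u|$ that equals $|u|^{-2}$ off $\V$. Then $\tom:=d\tilde j$ is supported in $\V$, and
$$|\tom|\le CW,\qquad|j-\tilde j|^2\le CW .$$
Define the measure $\sigma=W1_\V\,dv_g$.

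\begin{lem}\label{outer}
If $\dist(x,\V)$ is admissible, then $\nu(x)\le C(\dist(x,\V)^{-2}+L)$. If $x\in\V$ and $r$ is small and admissible, then $cr^m\le\sigma(B_r(x))\le Cr^m$.
\end{lem}

\begin{proof}
Since $d^*j=0$, we can write $j=d^*G\tom+\Pi(j-\tilde j)+j_H$, where $j_H$ is harmonic and $|j_H|^2\le CL$. Split the two sources into their parts inside and outside $B_{2r}(x)$. By (F2), the outer parts contribute at most $C/r$ on $B_r(x)$. By (\ref{trace}), the inner parts have squared $L^2$ norm at most $CL\sigma(B_{2r})+Cr^m$. Thus
$$\int_{B_r(x)}e\le C\big(r^m+Lr^n+L\sigma(B_{2r}(x))\big).$$
The second claim now follows from (F2). For the first, (F3) gives the stated bound for $|du|^2$, and comparison in (\ref{nueq}) gives it for $\nu$.
\end{proof}

In particular, for admissible $t\le r$,
\begin{equation}\label{mink}
|N_t(\V)\cap B_r|\le Ct^2r^m .
\end{equation}
By a \emph{blow-up} we mean a limit as in (F4) of the rescalings of $u$ about points $x_\ep$ at admissible scales $r_\ep\to0$, with the energy normalized by $\pi\log(r_\ep/\ep)$. By Lemma \ref{outer}, blow-ups have no smooth part.

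\section{Reduction to a Thin Tube}

The index bound implies, after passing to a subsequence, that all but finitely many points of $M$ lie in a ball on which $u_\ep$ is stable for all small $\ep$. Fix such a ball $U$. Let $\mathscr D\subset[1,\infty)$ be the set of $\theta$ for which some blow-up centered in $U$ is, in the unit ball, a plane through the origin with density $\theta$. By a diagonal argument, the densities of $V$ and of all blow-ups centered in $U$ lie in $\mathscr D$ almost everywhere. So we need to prove that $\mathscr D\subset\Z$.

\subsection{Improvement of flatness}
For $x\in\V$, let $h(x,r)$ be the least $h$ such that $\V\cap B_r(x)$ lies within $hr$ of an $m$-plane through $x$, in normal coordinates. Given $\delta>0$, put
$$\hat h(x,r)=\max\{h(x,r),\ \delta L^{-1/2},\ r^{1/2}\}.$$
The next lemma adapts Allard's argument \cite{Al1}.

\begin{lem}\label{allard}
Let $x_\ep\in\V$, let $r_\ep$ be admissible, and suppose that $h:=\hat h(x_\ep,r_\ep)\to0$, so that the blow-up in $B_1$ is a plane with some density $\theta$. Then, along a subsequence, one of the following holds.
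\begin{itemize}
\item[(i)] $\limsup h(x_\ep,\vartheta r_\ep)/h\le C(n)\vartheta$ for every $\vartheta\le1/4$.
\item[(ii)] The plane \emph{splits}: at a set of its points of positive measure, the blow-up at scale $hr_\ep$ consists of at least two parallel planes, whose densities add up to $\theta$.
\end{itemize}
\end{lem}

\begin{proof}
Rescale so that $r_\ep=1$, and use coordinates $(y,z)\in\R^m\times\R^2$ in which $\V\cap B_1\subset\{|z|\le h\}$. The metric is Euclidean up to $O(h^4)$, which affects none of the estimates below. All integrals are over interior regions.

By Lemma \ref{outer}, $e\le C|z|^{-2}+CLh^4$ where $|z|\ge2h$, so this region has energy $o(L)$. The trace of $T$ in the $z$-directions is $|d_yu|^2+2W$. Testing $\dv T=0$ with a cutoff times $z$, we get
\begin{equation}\label{cacc}
\int|z|^2e+\int|d_yu|^2\le CLh^2 .
\end{equation}

For bounded smooth $\phi\ge0$ with bounded gradient, and a cutoff $\chi(z)$, put
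$$m_\phi(y)=\frac1{\pi\log(r_\ep/\ep)}\int\chi(z)\,\phi(z/h)\,e\,dz .$$
By $\dv T=0$ and (\ref{cacc}), $\nabla m_\phi=\dv X+X'$ with $\|X\|_{L^1}\le Ch^2$ and $\|X'\|_{L^1}\le C$. Nonnegative functions with these properties are precompact in $L^1_{loc}$, by Allard's strong constancy lemma (\cite{Al2}; see also \cite{DDG}). Hence $m_\phi(y)\to\int\phi\,d\mu_y$ in $L^1_{loc}$, for measures $\mu_y$ of mass $\theta$ on the closed unit disk. For a.e.\ $y$, the blow-up at $(y,0)$ at scale $h$ is then $\mathcal H^m\otimes\mu_y$. By (F4), $\mu_y$ is a finite sum of atoms.

If (ii) fails, then $\mu_y=\theta\delta_{b(y)}$ for a.e.\ $y$, with $|b|\le1$. Taking for $\phi$ the coordinate functions, we find
$$\theta\,\nabla b=-\lim\frac{1}{\pi h\log(r_\ep/\ep)}\int\chi\,d_zu\cdot d_yu\,dz .$$
By the $z$-components of $\dv T=0$, the expression under the limit has divergence $O((1+Lh^4)/(Lh))=o(1)$. So $b$ is harmonic.

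Finally, let $x'=(y',z')\in\V\cap B_{1/2}$ and $F=|z-hb(y')|^2$. Since $T:\nabla^2F\ge0$, the monotonicity formula holds with weight $F$. Comparing the radius $L^{-1}$ with a small fixed radius $t$, and using (F2), we obtain
$$F(x')\le CL^{-2}+\frac{C}{Lt^m}\int_{B_t(x')}Fe\le Ch^2\Big(\sup_{B_t(y')}|b-b(y')|^2+t^2\delta^{-2}+o(1)\Big).$$
Letting $t\to0$, we see that $\V$, stretched by $1/h$ in the $z$-directions, converges uniformly to the graph of $b$. This gives (i).
\end{proof}

Fix $\vartheta$ with $C(n)\vartheta<\vartheta^{1/2}$. As long as $\hat h=o(1)$ and no splitting occurs, we then have
\begin{equation}\label{decay}
\hat h(x,\vartheta r)\le\max\{\vartheta^{1/2}\hat h(x,r),\ \delta L^{-1/2}\}.
\end{equation}

\subsection{The tube}
Put $A=1000$.

\begin{prop}\label{tube}
Suppose that $\mathscr D\not\subset\Z$. After dilating the metric, and renaming the parameter $\ep$ accordingly, there are coordinates $x=(y,z)$ on a ball $B_{L^A}$, a number $\theta\notin\Z$, and a graph $\Sigma=\{z=F(y)\}$ with the following properties.
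\begin{itemize}
\item[(T1)] The dilation factor is at least $L^{3A}$, $u$ is stable in $B_{L^A}$, and $g$ is $L^{-2A}$-close there to the Euclidean metric in $C^3$.
\item[(T2)] $F(0)=0$, $\nabla F(0)=0$, $|\nabla F|=o(1)$, and $|\nabla^2F|=o(L^{-1/2})$. The set $\V\cap B_{L^A}$ lies within $o(L^{-1/2})$ of $\Sigma$.
\item[(T3)] The blow-up at unit scale about any sequence of points of $\Sigma$ is the horizontal plane with density $\theta$.
\item[(T4)] In $B_{L^A}$, $\nu\le C\dist(\cdot,\V)^{-2}$ wherever $\dist(\cdot,\V)\ge\ep^{1-\alpha}$.
\end{itemize}
\end{prop}

\begin{proof}
Choose $\theta\in\mathscr D\setminus\Z$ with $\theta<\inf(\mathscr D\setminus\Z)+1$. A plane of density $\theta$ cannot split, since each piece would have density at most $\theta-1$, and hence integer density.

Let $(x_\ep,r_\ep)$ realize $\theta$, with $x_\ep\in\V$. At each $x\in\V\cap B_{r_\ep/4}(x_\ep)$ we iterate (\ref{decay}), from $r=r_\ep/4$ down to $r=L^{-4A}r_\ep$. By (F1), (F2) and (\ref{cacc}), the ratio $L^{-1}r^{-m}\int_{B_{r/2}(x)}e$ changes by $O(\hat h^2)$ in each step, and the optimal plane turns by $O(\hat h)$. There are $O(\log L)$ steps, so both changes sum to $o(1)$. The density therefore remains $\theta+o(1)$, no splitting occurs, and the iteration continues to the end.

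Since $\delta$ is arbitrary, $h(x,r)=o(L^{-1/2})$ for $L^{-4A}r_\ep\le r\le L^{-2}r_\ep$. Take $L^{-3A}r_\ep$ as the new unit of length. Each unit ball centered on $\V$ now carries an almost horizontal plane, and the planes of overlapping balls are $o(L^{-1/2})$-close. Patching them with a partition of unity in $y$ gives $F$. Property (T4) follows from Lemma \ref{outer}.
\end{proof}

Let $d$ be the degree of $u$ on a circle linking $\Sigma$. The next lemma follows an argument of \cite{PS2}.

\begin{lem}\label{degree}
We have $|d|\ge2$.
\end{lem}

\begin{proof}
By (T2) and (T4), $j$ converges in $L^1_{loc}(\R^n)$, and locally uniformly away from $\{z=0\}$, to a coclosed form bounded by $C/|z|$. Its differential is $2\pi d$ times the current of integration over that plane. So the limit is $d$ times the angle form of the $z$-plane. Consequently $z\cdot d_zu\to0$ in $L^2_{loc}$, while $d_yu$ is bounded in $L^2_{loc}$ by (\ref{cacc}). Testing $\dv T=0$ with $\chi_1(y)\chi_2(z)z$ now gives
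\begin{equation}\label{virial}
\int\chi_1\chi_2\,(|d_yu|^2+2W)=\pi d^2\int\chi_1\,dy+o(1).
\end{equation}

We recall the slicing formula of Pigati and Stern \cite[Section 1.3]{PS2}. For $y=y_\ep$ outside a set of arbitrarily small measure, and along a subsequence, the zeros of $u(y,\cdot)$ lie in finitely many disks of radius $O(\ep)$, with centers $z_i$ and degrees $d_i$, and
$$\theta=\lim\Big(\sum_id_i^2+2\sum_{i<l}d_id_l\frac{|\log|z_i-z_l||}{L}\Big).$$
We may assume that $\int W\,dz$ is bounded on these slices. Merging disks at distance $O(\ep)$ does not change the formula, so we may also assume that $|u|$ is as close to $1$ as we like on the boundaries of the disks.

Since $\theta\notin\Z$, at least two of the $d_i$ are nonzero. If $|d|\le1$, it follows that $\sum|d_i|\ge2+|d|$. By (\ref{modica}) and the area formula,
$$\int2W\,dz\ge(1-o(1))\int(1-|u|^2)|\det d_zu|\,dz\ge\frac\pi2\sum|d_i|-o(1)\ge\pi d^2+\frac\pi2-o(1).$$
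This contradicts (\ref{virial}).
\end{proof}

For the rest of the paper we work in the setting of Proposition \ref{tube}, and aim for a contradiction.

\subsection{Thin points}
We also need flatness at scales close to $\ep$. Put
$$r_+=\ep^{1-1/25},\qquad r_-=\ep^{1-1/100},\qquad K=100n,$$
and let $I$ be the set of dyadic radii in $[\ep^{1-1/50},\ep^{1-1/30}]$. Given $\delta_\ep\to0$ and $r\in I$, call $x\in\V$ \emph{$r$-thin} if there is an $m$-plane $P$ through $x$ such that, in $B_{Kr}(x)$, the set $\V$ lies within $\delta_\ep rL^{-1/2}$ of $P$, and $P$ lies within $\delta_\ep r$ of $\V$. Let $\B_r$ be the set of points of $\V$ that are not $r$-thin.

\begin{lem}\label{thin}
If $\delta_\ep\to0$ slowly enough, then, uniformly in $x_0$,
$$\frac1{|I|}\sum_{r\in I}r_+^{-m}\,\sigma\big(N_{2r}(\B_r)\cap B_{2r_+}(x_0)\big)\to0 .$$
\end{lem}

\begin{proof}
Let $D_r(x)$ be the increase of $L^{-1}t^{-m}\int_{B_t(x)}e$ between $t=L^{-3}r$ and $t=L^3r$. By (F1), its average over $r\in I$ is at most $C\log L/L$. Call $x\in\V$ good for $r$ if
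$$\sigma\big(\{D_r>L^{-1/2}\}\cap B_t(x)\big)\le L^{-1/4}t^m\qquad\text{for all }t\in[r,L^3r].$$
By Chebyshev's inequality and the Vitali covering lemma, the points of $B_{2r_+}(x_0)$ that are not good have $\sigma$-measure $o(r_+^m)$ on average over $r$.

Let $x$ be good and $t\in[r,L^2r]$. By Lemma \ref{outer}, points with $D_r\le L^{-1/2}$ are asymptotically dense in $\V$ at scale $t$. So the blow-up at $(x,t)$ is a cone about each point of its support, and hence a plane. This plane does not split: otherwise the density would drop by a definite amount, between the scales $t$ and $t/L$, on a set of $\sigma$-measure at least $ct^m$. Iterating (\ref{decay}) from $t=L^2r$ gives $h(x,2Kr)=o(L^{-1/2})$. Thus $x\notin N_{2r}(\B_r)$.
\end{proof}

\section{Two Identities for the Second Variation}

All variations from now on are compactly supported in the stable ball. We write $Q(\cdot,\cdot)$ for the bilinear form of $Q$. For a function $\phi$,
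\begin{align}
Q(\phi w)&=Q(w,\phi^2w)+\int|d\phi|^2|w|^2,\label{ims}\\
Q(\phi w,w')&=Q(w,\phi w')-\int w'\cdot\big(2\langle d\phi,dw\rangle+w\,\Delta\phi\big).\label{comm}
\end{align}
By stability, $\|w\|_s^2:=Q(w)+s^{-2}\int|w|^2$ defines a norm for each $s>0$.

\begin{lem}\label{module}
If $s\le1$ and $|\phi|+s|d\phi|\le1$, then
$$\|\phi w\|_s\le C\|w\|_s,\qquad\Big|\int\phi\,w\cdot\partial_lw'\Big|\le Cs\|w\|_s\|w'\|_s .$$
\end{lem}

\begin{proof}
If $\sum\phi_i^2$ is constant, then (\ref{ims}) gives $\sum Q(\phi_iw)=(\sum\phi_i^2)Q(w)+\sum\int|d\phi_i|^2|w|^2$. Applying this to $\phi$ and $(2-\phi^2)^{1/2}$ proves the first bound. Applying it to a partition of unity reduces the second bound to the case where $w$ and $w'$ are supported in a ball $B_s(x_0)$. That case follows from (\ref{comm}), with the coordinates of $x-x_0$ as multipliers, and the Cauchy-Schwarz inequality for $Q$.
\end{proof}

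We extend $Q$ to $\R^2$-valued forms and spinors by using the covariant derivative. Passing to components in an orthonormal frame, or using Euclidean formulas for the derivatives of a multiplier, produces error terms $\int\phi\,w\cdot w'$ and $\int\phi\,w\cdot\partial_lw'$, where $\phi$ carries a factor $L^{-2A}$. By Lemma \ref{module}, these are negligible in everything that follows, and we do not display them. In particular, stability holds for forms and spinors up to such terms.

\subsection{Translating part of the vortex set}
The first identity evaluates $Q$ on the translations of $u$, weighted by a function $f$ and corrected by a change of phase. Only the derivative of $f$ in the vortex cores appears on the right-hand side.

\begin{prop}\label{earn}
Let $f$ be a function and $a$ a one-form, both compactly supported. Put
$$\psi=a-fj,\qquad\bv=f\,du+\psi\,Ju=f\,\Xi+a\,Ju .$$
Then
\begin{multline*}
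Q(\bv)+\int(1-|u|^2)|\nabla\psi|^2=\int(|du|^2-|j|^2)|df|^2+|da-f\omega|^2+|d^*a|^2\\
+O\Big(\sup|\mathrm{Ric}|\int\nu f^2+|a|^2\Big).
\end{multline*}
\end{prop}

\begin{proof}
We omit the Ricci terms. Both $du$ and $Ju$ solve the linearized equation, so
$$Q(f\,du)=\int|df|^2|du|^2,\qquad Q(\psi Ju)=\int|u|^2|\nabla\psi|^2,$$
and
$$Q(f\,du,\psi Ju)=\int\nabla_l\psi_k\,(j_k\partial_lf+f\nabla_kj_l)=\int\langle\nabla\psi,\nabla(fj)\rangle-\langle d\psi,f\omega\rangle .$$
By the Weitzenb\"ock formula, the last integral equals $\int\langle d\psi,df\wedge j\rangle+\langle df,j\rangle\dv\psi$, and $\int|\nabla\psi|^2=\int|d\psi|^2+|\dv\psi|^2$. Now complete the squares, using
$$d\psi+df\wedge j=da-f\omega,\qquad\dv\psi+\langle df,j\rangle=\dv a,$$
and $|df\wedge j|^2+\langle df,j\rangle^2=|df|^2|j|^2$.
\end{proof}

\subsection{A family of Dirac operators}
Let $S=\C^{2^{m+1}}$ carry $2m+3$ anticommuting Hermitian involutions
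$$\gamma_1,\dots,\gamma_n,\qquad\gamma_0,\qquad\tilde\gamma_1,\dots,\tilde\gamma_m .$$
In an orthonormal frame, the first $n$ of them define Clifford multiplication by forms, a spin connection for which the others are parallel, and the skew-adjoint operator $\slashed D=\sum\gamma_l\nabla_l$. For $k\in\R$, put
$$b=\sqrt2/\ep,\qquad\Phi_k=(bu,k)\in\R^3,\qquad\nu_k=\nu+k^2 .$$
For $\Psi$ with values in $\R^3\otimes S$, define
$$\mathbb D_k\Psi=\slashed D\Psi+\gamma_0\,\Phi_k\times\Psi .$$
We parametrize $\Psi$ by an $\R^2\otimes S$-valued field $v$ and a spinor $\eta$:
\begin{equation}\label{param}
\Psi=(Jv,-\gamma_0\lambda),\qquad\lambda=b^{-1}\nu_k\eta,\qquad\zeta:=v-(du+k\gamma_0Ju)\eta .
\end{equation}

\begin{prop}\label{dirac}
For compactly supported $\Psi$,
$$\int|\mathbb D_k\Psi|^2=Q(v)+\int\frac{\ep^2}2\nu_k^2|\nabla\eta|^2+\nu_k|\zeta|^2+\frac{\mathrm{scal}}4|\Psi|^2 .$$
\end{prop}

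\begin{proof}
Put $\slashed D_k=\slashed D+k\gamma_0J$ and $\mathsf m=du+k\gamma_0Ju$. Then
\begin{equation}\label{comps}
\mathbb D_k\Psi=\big(J(\slashed D_kv+bu\lambda),\ \gamma_0(\slashed D\lambda+b\,u\cdot v)\big).
\end{equation}
The operator $\slashed D_k$ is skew-adjoint, and
$$\slashed D_k^2=\slashed D^2-k^2,\qquad\slashed D_k(u\lambda)=\mathsf m\lambda+u\slashed D\lambda,\qquad\mathsf m^*\mathsf m=|du|^2+k^2|u|^2 .$$
Apart from the scalar curvature term, the Lichnerowicz formula therefore gives
$$\int|\mathbb D_k\Psi|^2=\int|\nabla v|^2+k^2|v|^2+b^2|u\cdot v|^2+|\nabla\lambda|^2+b^2|u|^2|\lambda|^2-2\nu_k\,\mathrm{Re}\langle v,\mathsf m\eta\rangle .$$
By (\ref{nueq}), $\Delta\nu_k=b^2(|u|^2\nu_k-\mathsf m^*\mathsf m)$. Hence
$$\int|\nabla\lambda|^2+b^2|u|^2|\lambda|^2=\int b^{-2}\nu_k^2|\nabla\eta|^2+\nu_k|\mathsf m\eta|^2 .$$
Completing the square in $v-\mathsf m\eta$ leaves $Q(v)$.
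\end{proof}

\section{A Poincar\'e Inequality on the Vortex Set}

For a function $f$, write
$$[f]^2=\int Wf^2,\qquad\G(f)=\int W|df|^2,\qquad q_f(y)=\int f\,\tom(\partial_{z_1},\partial_{z_2})\,dz .$$
Then $q_1=2\pi d$. Since $\tom$ is closed,
\begin{equation}\label{gradq}
|\nabla q_f|(y)\le C\int W|df|\,dz .
\end{equation}
Let $\bar f(y)$ be the mollification of $q_f/(2\pi d)$ at unit scale. Let $\chi_\Sigma=\chi_0(z-F(y))$, where $\chi_0$ is a cutoff equal to $1$ on the unit disk.

\begin{prop}\label{poinc}
If $n\le5$ and $\ep$ is small, then every $f\in C_c^\infty(B_{L^{A/2}})$ satisfies
$$[f-\chi_\Sigma\bar f]^2\le L^3\G(f)+L^{-A}\int\nu f^2 .$$
\end{prop}

The proof occupies the rest of this section. Suppose that the inequality fails along a sequence. Replace $f$ by $f-\chi_\Sigma\bar f$ and normalize. By (\ref{gradq}) and (T4), we obtain functions with
\begin{equation}\label{contra}
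[f]=1,\quad\G(f)\le CL^{-3},\quad\int\nu f^2\le CL^{A+1},\quad\int\Big(\int_{B_1(y)}|q_f|\Big)^2dy\to0 .
\end{equation}
We will use $f$ to construct a variation on which $Q$ is negative.

\subsection{An almost null field}
Let $a$ be the one-form $d^*G(f\tom)+\Pi(f(j-\tilde j))$, cut off at a radius comparable to $L^A$. Define $\psi$ and $\bv$ as in Proposition \ref{earn}. We write $v_X=\bv(X)$, and set
$$e_f=\tfrac12|\bv|^2+Wf^2,\qquad T_f=e_f\,g-\bv\cdot\bv .$$
Up to negligible terms coming from the cutoff and from harmonic forms,
$$d^*a=0,\qquad da-f\omega=df\wedge(j-\tilde j)-d^*G(df\wedge\tom).$$
So (\ref{core}), (\ref{trace}) and Proposition \ref{earn} give
\begin{equation}\label{null}
\int e_f\le CL,\qquad Q(\bv)+\int(1-|u|^2)|\nabla\psi|^2+|da-f\omega|^2+|d^*a|^2\le CL^{-2}.
\end{equation}
By Lemma \ref{module} and the Cauchy-Schwarz inequality for $Q$, it follows that
\begin{equation}\label{null2}
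Q(\bv,\mathcal M\bv)=o(1)\quad\text{for every matrix field $\mathcal M$ that is bounded in $C^1$.}
\end{equation}

\begin{lem}\label{far}
For $\ep^{1-\alpha}\le t\le1$, we have $\int_{N_{2t}(\V)\setminus N_t(\V)}e_f\le C$. Moreover,
$$\int_{N_1(\Sigma)}\dist(\cdot,\Sigma)^2\,e_f\to0 .$$
\end{lem}

\begin{proof}
Recall that $e_f\le|a|^2+CWf^2$, and that $\Pi(f(j-\tilde j))$ is bounded in $L^2$. On $N_{2t}\setminus N_t$ we estimate $d^*G(f\tom)$ by Schur's test. Indeed, by (F2) and (\ref{mink}),
$$\int\frac{d\sigma(x')}{|x-x'|^{n-1}}\le\frac Ct\quad(x\notin N_t),\qquad\int_{N_{2t}\setminus N_t}\frac{dx}{|x-x'|^{n-1}}\le Ct\quad(x'\in\V).$$
This proves the first claim.

By that claim, (T2) and (\ref{null}), the region $N_{t}(\Sigma)$ contributes at most $Ct^2+o(1)$ to the second integral. It remains to show that $e_f\to0$ in $L^1(N_1(\Sigma)\setminus N_t(\Sigma))$ for fixed $t$. Since $\sqrt W=\ep\nu/2$, the terms $Wf^2$ and $\Pi(f(j-\tilde j))$ are bounded there, in integral norm, by $\ep L^C$.

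For $d^*G(f\tom)$, apply the homotopy formula for the vertical retraction onto $\Sigma$. For any $m$-form $\varpi$, it gives
$$\Big|\int f\tom\wedge\varpi\Big|\le C\int\big|q_f\big|\,\big|\varpi|_\Sigma\big|\,dy+o(1)\int W\big(|f|+|df|\big)\|\varpi\|_{C^1},$$
where the $C^1$ norm is taken near the point of integration. We take for $\varpi$ the kernel of $d^*G$, which is smooth near $\Sigma$ and integrable over $\Sigma$. The claim then follows from (\ref{contra}) and Young's inequality.
\end{proof}

\begin{lem}\label{psi}
We have $\int(1-|u|^2)|\psi|^2\le\ep^{1/8}$.
\end{lem}

\begin{proof}
The form $\psi=\psi[f]$ depends linearly on $f$. By (\ref{trace}), and the formulas for $d\psi$ and $\dv\psi$ in the proof of Proposition \ref{earn}, any $f'$ satisfies
$$\int(1-|u|^2)|\psi[f']|^2\le L^C\min\Big\{[f']^2,\ \ep^2\int\nu\,(|df'|^2+f'^2)\Big\}.$$
So it suffices to find $\tilde f$ with $|\tilde f|\le|f|$ and
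$$[f-\tilde f]^2+\ep^2\int\nu|d\tilde f|^2\le\ep^{1/7}L^C .$$

Let $\phi_i$ be a partition of unity subordinate to balls $B_i$ of radius $\ep^{6/7}$. Let $f_i$ be the truncation of $f$ at the levels $\pm M_i$, where
$$M_i^2=C\ep^{2-n-1/7}\int_{2B_i}\nu f^2 .$$
Put $\tilde f=\phi(\ep\nu)\sum\phi_if_i$, where $\phi=0$ on $[0,1]$ and $\phi=1$ on $[2,\infty)$. Using $|d\nu|\le C\nu/\ep$ and $n\le5$, we get
$$\ep^2\int\nu|d\tilde f|^2\le C\ep\,\G(f)+C\ep^{2/7}\int\nu f^2+C\ep^{-1}\sum M_i^2|B_i|\le\ep^{1/7}L^C .$$
Where $\ep^2\nu\le\ep^{1/7}$, we have $W(f-\tilde f)^2\le\ep^{1/7}\nu f^2$. On an $\ep$-ball that meets $B_i\cap\{\ep^2\nu\ge\ep^{1/7}\}$, the function $\nu$ is comparable to a constant and the mean of $|f|$ is at most $M_i$. By the Poincar\'e inequality, these balls contribute at most $C\ep^2\G(f)$ to $[f-\tilde f]^2$.
\end{proof}

\subsection{Pohozaev identities}
By (\ref{core}) and (\ref{null}),
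$$\dv\bv=-f\nu u+J\partial_\psi u,\qquad d\bv=J\,du\wedge\psi,$$
up to errors of size $CL^{-1}$ in $L^2$. Let $Y$ be a vector field, and put $\mathcal F=f\,\partial_Yu\cdot J\partial_\psi u$. The first formula, together with $dW=-\nu\,u\cdot du$, gives
\begin{equation}\label{P1}
\int v_Y\cdot\dv\bv\approx\int\mathcal F-Wf^2\dv Y .
\end{equation}
Integrating by parts and using the second formula instead, we get
\begin{equation}\label{P2}
\int v_Y\cdot\dv\bv\approx\int\tfrac12|\bv|^2\dv Y-\nabla Y:(\bv\cdot\bv)-\mathcal F .
\end{equation}
The omitted terms are of two kinds. Those involving $df$ or the $L^2$ errors are $O(L^{-1/2}\|Y\|_\infty)$. The others have the form $\int Y\otimes\psi\otimes\psi\otimes d|u|^2$, suitably contracted. After an integration by parts, they are $O(\ep^{1/20}\|Y\|_{C^1})$, by (\ref{null}) and Lemma \ref{psi}.

The force term $\mathcal F$ cancels in the sum of (\ref{P1}) and (\ref{P2}). At small scales it is negligible by itself. Indeed, (\ref{core}) and Lemma \ref{psi} give
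$$\int|f||\omega||\psi|+\big|d|u|^2\big||\psi|^2\le\ep^{-1+1/20},$$
and, up to a constant, this bounds $\int|\mathcal F|/\|Y\|_\infty$ and the integral of each product $|v_l\cdot(d\bv)_{kp}|$. So if $|Y|\le Cr_+$ and $|\nabla Y|\le CL$, then
\begin{equation}\label{small}
\int v_Y\cdot\dv\bv=-\int Wf^2\dv Y+o(1),\qquad\int T_f:\nabla Y=o(1).
\end{equation}
For such $Y$ and a bounded matrix $\mathcal H$ that is constant on each component of the support of $Y$, integration by parts also gives
\begin{equation}\label{small2}
\int v_Y\cdot\mathcal H_{kl}\partial_kv_l=\int\mathcal H_{kl}\Big(\tfrac12\,v_k\cdot v_l\,\dv Y-v_{\partial_kY}\cdot v_l\Big)+o(1).
\end{equation}

\subsection{Dilations at unit scale}
The sharp constant in Hardy's inequality $\int_{\R^m}|y|^2|d\varphi|^2\ge C\int_{\R^m}\varphi^2$ is $C=m^2/4$, which is less than $m$ when $m\le3$. So we can fix a smooth radial function $\varphi$, supported in $B_{1/2}$, with
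\begin{equation}\label{hardy}
\int_{\R^m}\varphi^2=1,\qquad\int_{\R^m}|y|^2|d\varphi|^2<m .
\end{equation}
For $x'\in\Sigma$, put $\varphi_{x'}=\varphi(|x-x'|)$ and $Z_{x'}=v_{x-x'}$. Let $P_\Sigma$ be the projection onto the tangent plane of $\Sigma$ at the nearest point, and set
$$\tau=\int_{N_1(\Sigma)}|P_\Sigma\bv|^2 .$$

\begin{lem}\label{big}
We have $\int_\Sigma Q(\varphi_{x'}Z_{x'})\,dx'\le2-c\tau+o(1)$.
\end{lem}

\begin{proof}
Put $Y=\int_\Sigma\varphi_{x'}^2(x-x')\,dx'$. By (\ref{ims}), (\ref{comm}) and (\ref{null2}), the left-hand side equals
$$\int_\Sigma\int|d\varphi_{x'}|^2|Z_{x'}|^2\,dx'-2\int v_Y\cdot\dv\bv+o(1).$$
Write $\dot\varphi=r\varphi'(r)$, where $r=|x-x'|$, and let $v_r$ be the radial component of $\bv$ about $x'$. Adding (\ref{P1}) and (\ref{P2}), we can rewrite this as
$$\int\!\!\int_\Sigma(\dot\varphi^2+2\varphi\dot\varphi)|v_r|^2-\tfrac12(m\varphi^2+2\varphi\dot\varphi)|\bv|^2+(n\varphi^2+2\varphi\dot\varphi)Wf^2\ dx'\,dx+o(1).$$

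If $\Sigma$ is a plane containing $x$, then $\int_\Sigma2\varphi\dot\varphi=-m$. By (\ref{hardy}), the inner integral is then $-2c|P_\Sigma\bv|^2+2Wf^2$, for some $c>0$. In general, put $t=\dist(x,\Sigma)+o(L^{-1/2})$. By (T2), the coefficients change by $O(t^2)$, except for the coefficient of the mixed tangential-normal term, which is $O(t)$. So the inner integral is at most
$$-c|P_\Sigma\bv|^2+2Wf^2+Ct^2e_f .$$
The last term has integral $o(1)$, by (\ref{null}) and Lemma \ref{far}.
\end{proof}

The positive term $2=2[f]^2$ appears because these variations also dilate the vortex cores. We remove it by undoing the dilation at a small scale.

\subsection{Thin cells}
We first show that $Wf^2$ does not concentrate on small subsets of $\V$.

\begin{lem}\label{nonconc}
Let $r\in I$, $\B\subset\V$, and $\rho\in\{r,r_+\}$. Then
$$L\int_{N_r(\B)}Wf^2\le C\int e_f(x)\,\rho^{-m}\sigma\big(N_{2r}(\B)\cap B_{2\rho}(x)\big)\,dx+o(1).$$
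\end{lem}

\begin{proof}
Let $\phi$ be nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. The field
$$Y=\int_{N_{2r}(\B)}\int_{r_-}^\rho t^{-m}\phi\Big(\frac{|x-x'|}t\Big)(x-x')\,\frac{dt}t\,d\sigma(x')$$
satisfies $|Y|\le C\rho$ and $|\nabla Y|\le CL$. Since $\mathrm{tr}\,T_f=me_f+2Wf^2$ and $T_f\le e_fg$, the second identity in (\ref{small}) gives
$$2\int_{N_{2r}(\B)}\int_{r_-}^\rho t^{-m}\int_{B_t(x')}Wf^2\,\frac{dt}t\,d\sigma(x')\le\int_{N_{2r}(\B)}\rho^{-m}\int_{B_{2\rho}(x')}e_f\,d\sigma(x')+o(1).$$
By Lemma \ref{outer}, the left-hand side is at least $cL$ times the integral of $Wf^2$ over $N_r(\B)\cap N_{r_-/2}(\V)$. Outside $N_{r_-/2}(\V)$, (T4) gives $W\le C\ep^{1/50}\nu$, so this region is negligible by (\ref{contra}).
\end{proof}

By Lemmas \ref{thin} and \ref{nonconc}, with $\rho=r_+$, we can fix $r\in I$ such that
$$\int_{N_r(\B_r)}Wf^2\to0 .$$
At an $r$-thin point $x_i$, let $(y',z')$ be coordinates adapted to its plane $P_i$. For any $r$-separated family of such points, we claim that
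\begin{equation}\label{cells}
\sum_i\int_{B_{Kr/2}(x_i)}r^{-2}|z'|^2e_f+|v_{y'}|^2\le C .
\end{equation}
In the ball of radius $\frac34Kr$, we have $|z'|\le\dist(\cdot,\V)+o(rL^{-1/2})$. So the first term is bounded by (\ref{null}) and Lemma \ref{far}, even over that larger ball. The second is then bounded by applying (\ref{small}) to a cutoff times $z'$, as in (\ref{cacc}).

Fix a small $\kappa>0$. Constants written $C$ do not depend on $\kappa$. Let $\B'$ be the set of thin points whose plane makes an angle of at least $\kappa^2$ with the horizontal. At such a point, choose a horizontal unit vector whose component normal to $P_i$ has length at least $\kappa^2/2$, and let $\mathbf n$ be the direction of that component.

Apply (\ref{small}) to a cutoff times $(z'\cdot\mathbf n)\,\mathbf n$, and sum over a maximal $r$-separated subset of $\B'$. Since $T_f(\mathbf n,\mathbf n)=e_f-|v_{\mathbf n}|^2$, the cut-off integrals of $e_f$ and $|v_{\mathbf n}|^2$ differ in total by $O(\sqrt L)$, by (\ref{null}) and (\ref{cells}). Hence
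$$\int_{N_{4r}(\B')}e_f\le C_\kappa(\tau+\sqrt L).$$
Lemma \ref{nonconc}, with $\rho=r$, now gives $\int_{N_r(\B')}Wf^2\le C_\kappa\tau/L+o(1)$.

Tile $\R^m$ by cubes of side $r$. Translate the tiling so that the points above the $\kappa r$-neighborhood of its faces carry at most $C\kappa$ of $\int Wf^2$. Two points of $\V\setminus(\B_r\cup\B')$ above the same cube are either within $2\sqrt n\,r$ of each other or at least $Kr$ apart. Choose one point $x_i$ from each resulting group. For each of them, define a cutoff $\chi_i=\chi'(y')\chi''(z')$, supported above the cube, as follows:
\begin{itemize}
\item $\chi'=1$ on the part of $P_i$ that lies above the cube and is at least $\kappa r/2$ away from its faces, and $|d\chi'|\le C/(\kappa r)$;
\item $\chi''=1$ for $|z'|\le\kappa^2e^{-1/\kappa}r$, $\chi''=0$ for $|z'|\ge\kappa^2r$, and $|z'||d\chi''|\le C\kappa$.
\end{itemize}
The supports of the $\chi_i$ are disjoint, and $\chi=\sum\chi_i$ satisfies
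\begin{equation}\label{cover}
\int\chi\,Wf^2\ge1-C\kappa-C_\kappa\tau/L-o(1).
\end{equation}
Summing Lemma \ref{far} over dyadic annuli, we also find
\begin{equation}\label{cut}
\sum_i\int|d\chi_i|^2|z'|^2e_f\le C\kappa+o(1),\qquad\sum_i\int|z'||d_{z'}\chi_i|\,e_f\le C .
\end{equation}

\subsection{Undoing the dilation of the cores}
Put $\xi=\sum\chi_iv_{z'}$. For $p=1,2$, write
$$W_p=\int\chi^pWf^2,\qquad\tau_p=\sum_i\int\chi_i^p|v_{y'}|^2,$$
so that $W_2\le W_1$ and $\tau_2\le\tau_1$. In this subsection, $\approx$ denotes equality up to $C\sqrt\kappa+o(1)$. We identify $P_i$ with the projection onto it. By (\ref{small}), (\ref{small2}), (\ref{cells}) and (\ref{cut}),
\begin{equation}\label{pair}
\sum_i\int\chi_i^pv_{z'}\cdot\dv\bv\approx-2W_p,\qquad\sum_i\int\chi_i^pv_{z'}\cdot(P_i:\nabla\bv)\approx\tau_p .
\end{equation}
By (\ref{ims}), (\ref{comm}) and (\ref{null2}), it follows that
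\begin{equation}\label{Qxi}
Q(\xi)\approx-2\sum_i\int\chi_i^2v_{z'}\cdot\big((I-P_i):\nabla\bv\big)\approx4W_2+2\tau_2 .
\end{equation}
In particular, $\|\xi\|_r\le C$ and $\int|\xi|^2\le Cr^2$. Near the support of $\xi$ we have $\int_\Sigma\varphi_{x'}^2\,dx'=1+o(1)$. So (\ref{ims}) and stability give
\begin{equation}\label{Qxi2}
\int_\Sigma Q(\varphi_{x'}\xi)\,dx'\le Q(\xi)+o(1).
\end{equation}

Next we compute the cross term. By (\ref{comm}) and (\ref{null}),
$$\int_\Sigma Q(\varphi_{x'}Z_{x'},\varphi_{x'}\xi)\,dx'=-\int\xi\cdot(\mathcal H:\nabla\bv)+o(1),$$
where
$$\mathcal H=\int_\Sigma2\varphi_{x'}^2I+d(\varphi_{x'}^2)\otimes(x-x')\,dx' .$$
The matrix $\mathcal H$ is bounded in $C^1$, and equals $2I-P_\Sigma+o(1)$ on the support of $\xi$. By Lemma \ref{module}, we may freeze it on each cell, at a total cost $O(r\sqrt L)$. On the $i$th cell it then equals $2I-P_i+\mathcal E_i$, with $|\mathcal E_i|\le C\kappa^2$.

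The contribution of the $\mathcal E_i$ is $O(\kappa^2)+o(1)$. For their normal-normal blocks, this follows from (\ref{small2}) and (\ref{cut}), because only terms containing $d_{z'}\chi_i$ survive. In the other blocks, we may exchange the two indices of $\nabla\bv$, at a total cost $o(1)$, so that the derivative falls on a component of $v_{y'}$. Let $\tilde\chi_i$ be a cutoff at scale $r$ equal to $1$ on the $i$th cell. Lemma \ref{module} bounds these terms by
$$C\kappa^2\,\|\xi\|_r\Big(\sum_ir^2\|\tilde\chi_iv_{y'}\|_r^2\Big)^{1/2},$$
and the last factor is bounded by (\ref{ims}), (\ref{null2}) and (\ref{cells}). Using (\ref{pair}), we conclude that
\begin{equation}\label{cross}
\int_\Sigma Q(\varphi_{x'}Z_{x'},\varphi_{x'}\xi)\,dx'\approx4W_1+\tau_1 .
\end{equation}

Finally, we apply stability to the variations $\varphi_{x'}(Z_{x'}-\xi)$. Combining Lemma \ref{big} with (\ref{cover}) and (\ref{Qxi})--(\ref{cross}), we get
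\begin{align*}
0\le\int_\Sigma Q\big(\varphi_{x'}(Z_{x'}-\xi)\big)\,dx'&\le2-c\tau-2(4W_1+\tau_1)+4W_2+2\tau_2+C\sqrt\kappa+o(1)\\
&\le-2-(c-C_\kappa/L)\tau+C\sqrt\kappa+o(1).
\end{align*}
This is false when $\kappa$ and $\ep$ are small, and Proposition \ref{poinc} follows. \qed

\section{Spectral Flow and the Degree of the Tube}

We now show that $|d|\le1$. Rescale once more, so that the unit of length of the previous section becomes $s=L^{-100}$, and put $R=L^{30}$. The cutoff $\chi_\Sigma$ now has scale $s$.

Extend $u$ and $g$ from $B_{4R}$ to $\R^n$ as follows. Precompose $u$, in the variables $y$ and $z$ separately, with smoothed radial retractions onto the balls of radius $5R$, and make $g$ Euclidean near infinity. By (T2) and (T4), $|u|\ge\beta$ and $|du|\le C/|z|$ wherever $|z|\ge R/4$. On $L^2(\R^n,\R^3\otimes S)$, consider the self-adjoint operators
$$\A_k=-i\,\mathbb D_k+\gamma_0+B,\qquad B=\sum_{l=1}^my_l\tilde\gamma_l .$$
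Equivalently, $\A_k=-i\slashed D+B+\gamma_0(H+1)$, where $H=-i\,\Phi_k\times$ has the eigenvalues $0$ and $\pm|\Phi_k|$. In this section $\|\cdot\|$ is the $L^2$ norm, and $\Psi^\perp$ is the component of $\Psi$ orthogonal to $\Phi_k$.

Since $B$ anticommutes with the other terms, up to a bounded operator,
\begin{equation}\label{w1}
\|\A_k\Psi\|^2\ge\|(\A_k-B)\Psi\|^2+\||y|\Psi\|^2-C\|\Psi\|^2 .
\end{equation}
We can also expand the square by separating off the term $\gamma_0(H+1)$. The cross term is then bounded by $C\ep^{-1}|du||\Psi||\Psi^\perp|$, because it vanishes when $\Psi$ is parallel to $\Phi_k$. This gives
\begin{equation}\label{w2}
\|\A_k\Psi\|^2\ge\|(-i\slashed D+B)\Psi\|^2+\|\Psi\|^2+\frac c{\ep^2}\int_{\R^n\setminus\V}|\Psi^\perp|^2-C\int\frac{|du|^2+\ep^{-2}1_\V}{1+\ep^2k^2}|\Psi|^2 .
\end{equation}
Consequently, $\|\A_k\Psi\|\ge\frac9{10}\|\Psi\|$ if $\Psi$ is supported in $\{|y|\ge R/4\}$ or in $\{|z|\ge R/4\}$, or if $|k|$ is large enough. So $\A_k$ has no essential spectrum in $[-\frac34,\frac34]$, and its spectral flow over $k\in\R$ is defined.

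We will use the oscillator
$$\mathcal O=-i\sum_{l=1}^m\gamma_l\partial_l+B\qquad\text{on }L^2(\R^m,S).$$
The spectrum of $\mathcal O^2$ is $\{0,2,4,\dots\}$. Its kernel is $e^{-|y|^2/2}S_0$, where $S_0\subset S$ is two-dimensional. The operators $\gamma_{n-1},\gamma_n,\gamma_0$ act on $S_0$ as Pauli matrices.

\begin{lem}\label{flow}
The spectral flow of $\A_k$ is $\pm2d$.
\end{lem}

\begin{proof}
The estimates (\ref{w1}) and (\ref{w2}) persist when we deform $g$ to the Euclidean metric and $u(y,z)$ to $u(0,z)$. The operator then becomes the sum of $\mathcal O$ and an anticommuting operator in the $z$-variables. So it suffices to compute the spectral flow of
$$-i(\gamma_{n-1}\partial_{z_1}+\gamma_n\partial_{z_2})+\gamma_0(H+1)\qquad\text{on }L^2(\R^2,\C^3\otimes S_0).$$
After dilating $z$, we may assume that $|d\Phi_k|$ is as small as we like.

Add a fourth component, with potential $-1$ in place of $H+1$. This does not change the spectral flow. Identify $\C^3\oplus\C$ with $\C^2\otimes\C^2$, let $\mathsf f$ be the flip of the two factors, and let $\mathsf p=\sum\Phi_k^l\tau_l$, where the $\tau_l$ are the Pauli matrices. The potential is now the member $t=0$ of the family
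$$\tfrac{1+t}2\,\mathsf p\otimes1+\tfrac{1-t}2\,1\otimes\mathsf p+(1-t)\,\mathsf f,\qquad0\le t\le1 .$$
The eigenvalues of these matrices are $\pm|\Phi_k|+1-t$ and $\pm(t^2|\Phi_k|^2+(1-t)^2)^{1/2}$, which are bounded away from zero where $|\Phi_k|\ge2$. So the spectral flow does not depend on $t$.

At $t=1$ we obtain two copies of $\mathcal D+k\gamma_0\tau_3$, where $\mathcal D$ is the Jackiw-Rossi operator of the map $u(0,\cdot)$. Since $\mathcal D$ anticommutes with $\gamma_0\tau_3$, the spectral flow of each copy is the index of $\mathcal D$ with respect to this grading. That index is $\pm d$ \cite{JR,We}.
\end{proof}

\begin{prop}\label{modes}
Put $\mu=dk/(\theta L)$. For small $\ep$ and every $k$, the spectrum of $\A_k$ in $[-\frac12,\frac12]$ consists of at most one simple eigenvalue $E$. It satisfies $\big||E+\mu|-1\big|=o(1)$, uniformly in $k$, after possibly reversing the sign of $\mu$.
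\end{prop}

\begin{proof}
Take a unit eigenvector with eigenvalue $|E|\le\frac12$. By (\ref{w1}) and (\ref{w2}), its norm outside $B_{R/2}$ is $O(1/R)$. Cutting it off, we obtain $\Psi$ supported in $B_R$ with
$$\|\Psi\|=1+o(1),\qquad\|(\A_k-E)\Psi\|\le C/R,\qquad\|\mathbb D_k\Psi\|\le C .$$
If $|k|\ge L^2/\ep$, then (\ref{trace}) lets us absorb the last term of (\ref{w2}), which is a contradiction. So $|k|\le L^2/\ep$.

\emph{Step 1: Stability.} Let $k'=k$ if $|k|\ge1$, and $k'=1$ otherwise. Define $v,\lambda,\eta,\zeta$ by (\ref{param}), with $k'$ in place of $k$. Since $\|\mathbb D_{k'}\Psi\|\le C$, Proposition \ref{dirac} and stability give
\begin{equation}\label{gain}
\int\ep^2\nu_{k'}^2|\nabla\eta|^2+\nu_{k'}|\zeta|^2\le C .
\end{equation}
The second component of (\ref{comps}) equals $\gamma_0(b^{-1}\nu_{k'}\slashed D\eta+b\,u\cdot\zeta)$. Hence $\|u\cdot\zeta\|\le C\ep$. Next, multiply (\ref{nueq}) by $|\eta|^2$ and integrate by parts. Since $\|\zeta\|+\|v\|+\|\lambda\|\le C$, this gives $\int\nu_{k'}|\eta|^2\le C$.

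Proposition \ref{poinc}, applied to the components of $\eta$, now yields a function $\bar\eta(y)$ with
\begin{equation}\label{etabar}
[\eta-\chi_\Sigma\bar\eta]\le L^{-50},\qquad\int\sup_{B_s(y)}|\nabla\bar\eta|^2\,dy\le C .
\end{equation}

\emph{Step 2: The mode lives on the vortex set.} Put
$$t=b^{-1}\Phi_k\cdot\Psi,\qquad\mathsf s=\sum_{l=1}^2du^l\,(Jv)^l,\qquad\A^0=-i\slashed D+B+\gamma_0-E .$$
Since $\Phi_k\cdot(\Phi_k\times\Psi)=0$, we have $\|\A^0t+i\mathsf s\|\le CL^2/R$. The operator $\A^0$ is invertible, and $\|t\|\le C\|\A^0t\|_{H^{-1}}$. By (\ref{param}) and (\ref{core}),
\begin{equation}\label{source}
\mathsf s=-\omega\,\eta+\tfrac12k'\ep^2\,d\nu\,\gamma_0\eta+O\big(\sqrt\nu\,|u\cdot\zeta|+\sqrt W|\zeta|\big).
\end{equation}
By (\ref{trace}) and (\ref{gain}), the last term is $O(\ep L)$ in $H^{-1}$. The middle term is $\frac12k'\ep^2\slashed D(\nu\gamma_0\eta)$, up to an error of the same size. Finally, $\|\omega\eta\|_{H^{-1}}\le CL[\eta]$. Therefore
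$$\|t\|\le CL^2([\eta]+R^{-1}).$$

Off $\V$ we have $|\Psi|\le C|t|+|\Psi^\perp|$, and (\ref{w2}) gives
\begin{equation}\label{heavy}
\int_{\R^n\setminus\V}|\Psi^\perp|^2\le C\ep^2+C\int\ep^2\nu|\Psi|^2 .
\end{equation}
The part of the last integral where $\ep^2\nu$ is small can be absorbed into $\|\Psi\|^2$. On the remaining region, which contains $\V$, we have $|\Psi|^2\le CL^8W|\eta|^2+C|\zeta|^2$ and $\nu\ge c\ep^{-2}$. We conclude that $[\eta]\ge cL^{-4}$. By (\ref{etabar}) and Lemma \ref{outer}, $[\eta]$ is comparable to $\|\bar\eta\|_{L^2(\R^m)}$, which we write as $\|\bar\eta\|$.

\emph{Step 3: The mode is a translation.} For a spinor $\varphi$, put
$$\Psi_0\varphi=(J\,du\,\varphi,\ -b^{-1}\nu\gamma_0\varphi).$$
By (\ref{comps}) and the Clifford relations,
\begin{equation}\label{gram}
\begin{gathered}
\mathbb D_0(\Psi_0\varphi)=\sum_l\gamma_l\Psi_0\nabla_l\varphi,\qquad\Psi_0^*\Psi_0=2e,\qquad\Psi_0^*\gamma_l\Psi_0=-2\sum_pT_{lp}\gamma_p,\\
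\Psi_0^*B\Psi_0=-2eB,\qquad\Psi_0^*\gamma_0\Psi_0=-(2e-4W)\gamma_0 .
\end{gathered}
\end{equation}
Let $\varphi(y)$ be the mollification at scale $s$ of an $L^2$ function, cut off outside $B_{2R}$. Let $\chi_1=\chi_0(z-F(y))$ be a cutoff at unit scale. Pairing the equation for $\Psi$ with $\Psi_0\chi_1\varphi$, we get
\begin{equation}\label{test}
\big\langle(\A_0-E)\Psi_0\chi_1\varphi,\Psi\big\rangle+ik\,\langle\chi_1\varphi,\gamma_0\mathsf s\rangle=O\big(R^{-1}\|\Psi_0\chi_1\varphi\|\big).
\end{equation}
At scale $s$, and uniformly along $\Sigma$, the form $\omega$ converges weakly to $2\pi d$ times the horizontal plane. Put $\Omega=i\gamma_0\gamma_{n-1}\gamma_n$. By (\ref{etabar}) and (\ref{source}),
\begin{equation}\label{kterm}
i\,\langle\chi_1\varphi,\gamma_0\mathsf s\rangle=-2\pi d\,\langle\varphi,\Omega\bar\eta\rangle+o(1)\,\|\bar\eta\|\,\|\varphi\|_*,
\end{equation}
where $\|\varphi\|_*$ is the $L^2$ norm before mollification. Here the middle term of (\ref{source}) contributes $O(\ep L^C\|\varphi\|_*)$, after an integration by parts. Taking for $\varphi$ the mollification of $\Omega\bar\eta$, we deduce from (\ref{test}) that $|k|\le L^C$.

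Now let $t^\sharp=-\chi_\Sigma\,j\,\bar\eta$, and estimate $\A^0(t-t^\sharp)$ in $H^{-1}$. By (\ref{etabar}) and (\ref{source}), the term $\omega(\eta-\chi_\Sigma\bar\eta)$ and the errors above are $o(\|\bar\eta\|)$. The remaining terms are supported in $N_{Cs}(\Sigma)$. By (T4), the term containing $d\chi_\Sigma$ has $L^2$ norm at most $C\|\bar\eta\|/s$, while the others have $L^2$ norm at most $C\sqrt LR$. The two-dimensional inequality
$$\int_{N_{Cs}(\Sigma)}\phi^2\le Cs^2\log(1/s)\,\|\phi\|_{H^1}^2$$
therefore gives $\|t-t^\sharp\|\le C\sqrt{\log L}\,\|\bar\eta\|$.

Since $|k|\le L^C$, we also have $\int\ep^2\nu|\Psi|^2\le C\|\bar\eta\|^2$. Using (\ref{heavy}) and (\ref{core}), we arrive at
\begin{equation}\label{transl}
\|\Psi-\Psi_0\chi_\Sigma\bar\eta\|\le C\sqrt{\log L}\,\|\bar\eta\| .
\end{equation}
On the other hand, $\|\Psi_0\chi_\Sigma\bar\eta\|^2=(2\pi\theta+o(1))L\|\bar\eta\|^2$, by (T3) and (\ref{gram}).

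\emph{Step 4: The equation for $\bar\eta$.} Insert (\ref{gram}), (\ref{kterm}) and (\ref{transl}) into (\ref{test}), and divide by $-2\pi\theta L$. By (T3), at scale $s$ and uniformly along $\Sigma$, the tensor $T/(\pi\theta L)$ converges weakly to the projection onto the horizontal plane, times the area measure of that plane. By (T4), the term containing $d\chi_1$ is negligible. The mollification can be moved onto $\bar\eta$, by (\ref{etabar}). Setting
$$\mathcal O_\mu=\mathcal O+\gamma_0+\mu\Omega,$$
we find that, for all $\varphi\in C_c^\infty(\R^m,S)$,
\begin{equation}\label{eff}
\big|\langle(\mathcal O_\mu+E)\varphi,\bar\eta\rangle\big|\le o(1)\,\|\bar\eta\|\,\Big(\|\nabla\varphi\|+\|(1+|\mu|+|y|)\varphi\|\Big).
\end{equation}

The involutions $\gamma_0$ and $\Omega$ commute with each other and anticommute with $\mathcal O$. So
$$\mathcal O_\mu^2=\mathcal O^2+(\gamma_0+\mu\Omega)^2,$$
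and the last factor in (\ref{eff}) is at most $C(\|(\mathcal O_\mu+E)\varphi\|+\|\varphi\|)$. On $S_0$, the operator $\Omega$ is a scalar, which we may take to be $1$ after reversing the sign of $\mu$. Thus $\mathcal O_\mu$ has the simple eigenvalues $\mu\pm1$, with Gaussian eigenfunctions, and its other eigenvalues have modulus at least $\sqrt2$.

By (\ref{eff}) and duality, $-E$ lies within $o(1)$ of one of the numbers $\mu\pm1$, and $\bar\eta/\|\bar\eta\|$ lies within $o(1)$ of the corresponding eigenline. For a given $k$, only one of the two signs is possible. By (\ref{transl}), all unit eigenvectors of $\A_k$ with eigenvalue in $[-\frac12,\frac12]$ are then $o(1)$-close to a single line. No two of them can be orthogonal, which proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $V$ is not integral. Then $\mathscr D\not\subset\Z$ for some stable ball $U$. Proposition \ref{tube} and Lemma \ref{degree} give a tube of degree $|d|\ge2$.

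By Proposition \ref{modes}, $\A_k$ is invertible unless $k$ lies in one of the two intervals where $|\mu\pm1|\le\frac18$. On each of these intervals, $\pm\frac14$ are not eigenvalues of $\A_k$, and at most one eigenvalue lies between them. So each interval contributes at most $1$ to the absolute value of the spectral flow. By Lemma \ref{flow}, it follows that $2|d|\le2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{minmax}]
By \cite{St2}, the min-max solutions have energy $O(|\log\ep|)$ and Morse index at most two, and they admit a nonzero concentration varifold. So Theorem \ref{main} applies.
\end{proof}

\end{document}
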